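\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\title{The Lasserre hierarchy of a random simplicial complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{Definition}[section]
\newtheorem{definition}[defi]{Definition}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Las}{\operatorname{Las}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\hid}{\operatorname{hid}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\cc}{\mathbf{c}}

\begin{document}

\begin{abstract}
We determine the level at which the Lasserre, or sum-of-squares, hierarchy reaches the independence number of a dense random simplicial complex. For the random graph $G(n,1/2)$ this level is $(2/3+o(1))\log_2 n$, one third of the independence number. In dimension $k$ the fraction is $(2^{k+1}-1)^{-1/k}$. Slightly above this level, the integer part of the semidefinite bound equals the independence number. Slightly below it, the bound is too large by a power of $n$. We also estimate the bound at every level, and compare it with the hierarchy of theta numbers of Bachoc, Gundert and Passuello.
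\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The theta number of Lov\'asz \cite{Lov} is the first term of several sequences of semidefinite upper bounds for the independence number $\alpha(G)$ of a graph. The strongest one in common use is due to Lasserre \cite{Las,Lau}. Its $r$-th term $\Las_r(G)$ is the best bound that has a sum-of-squares proof of degree $2r$, and
\[
\vartheta(G)=\Las_1(G)\geq\Las_2(G)\geq\dots\geq\Las_{\alpha(G)}(G)=\alpha(G).
\]
For the random graph $G(n,1/2)$ the two ends of this chain are far apart. The independence number is close to $2\log_2 n$ \cite{BE}, while the theta number is of order $\sqrt n$ \cite{Ju}, and is in fact $(1+o(1))\sqrt n$ by recent work of Potechin and Xu \cite{PX}. Our aim is to find where along the chain the gap closes.

Bachoc, Gundert and Passuello \cite{BGP} extended the theta number to simplicial complexes and built a hierarchy $\vartheta_\ell$ on it. They estimated its constant levels for random graphs, and asked at which levels it comes close to the independence number. They also pointed to the difficulty of analyzing a whole hierarchy on a random complex.

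Questions of this kind have been studied intensively because of the planted clique problem. Feige and Krauthgamer \cite{FK} showed that level $r$ of the Lov\'asz--Schrijver hierarchy has value roughly $\sqrt{n/2^r}$, so that about $\log_2 n$ levels remove the polynomial gap. The Lasserre hierarchy proved much harder. After the first lower bounds of Meka, Potechin and Wigderson \cite{MPW}, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK} obtained
\[
\Las_r(G(n,1/2))\geq n^{1/2-C\sqrt{r/\log n}}
\]
for an unspecified constant $C$, and Pang \cite{Pa} treated the variant with an exact size constraint. These results place the level of convergence between a small multiple of $\log_2 n$ and $2\log_2 n$. To our knowledge its value was not known. For random hypergraphs, certificates of constant degree and lower bounds for low-degree polynomials are given in \cite{KLPR}.

We settle the question in every dimension. Let $X=X^k(n,1/2)$ be the random $k$-dimensional complex of Linial and Meshulam \cite{LM}. We prove that, with high probability,
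\[
\min\{r:\ \lfloor\Las_r(X)\rfloor=\alpha(X)\}=\frac{1+o(1)}{(2^{k+1}-1)^{1/k}}\,\alpha(X).
\]
The transition is abrupt. For graphs, sum-of-squares proofs of degree $(4/3+\varepsilon)\log_2 n$ certify the exact independence number, and those of degree $(4/3-\varepsilon)\log_2 n$ cannot certify the bound $n^{c\varepsilon}$, where $c>0$ is an absolute constant. By comparison, the theta numbers $\vartheta_\ell$ come within a polylogarithmic factor of $\alpha(G)$ only at $\ell\approx\alpha(G)/2$.

The threshold has a combinatorial meaning. It is the value of $r$ at which a typical independent set of size $r$ stops being contained in one of size $2r$. Beyond it, we bound the number of such extensions for \emph{every} independent set, precisely enough to recover $\alpha(X)$.

Below the threshold we use the pseudo-calibrated moments of \cite{BHK}, restricted to connected terms as in \cite{JPR}. The factorization of the moment matrix along minimum separators also comes from \cite{BHK}. What is new in this part is the estimate of the factors. Bounding graph matrices one at a time, as in \cite{AMP,BHK}, loses a factor that is exponential in the number of possible edges, and the threshold is lost with it. We sum over all edge sets inside the trace computation, which gives the exact exponent. We then write the intersection terms as matrix products, so that they inherit this estimate.

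Section \ref{sec:complexes} fixes notation, and Section \ref{sec:lasserre} defines the hierarchy and states the theorems. The upper bounds are proved in Section \ref{sec:extensions}, and the lower bound in Sections \ref{sec:diagrams} and \ref{sec:norms}. Section \ref{sec:theta} returns to the theta numbers.

\section{Random simplicial complexes}\label{sec:complexes}

The dimension $k\geq1$ is fixed and $n$ is large. The complex $X=X^k(n,1/2)$ has vertex set $[n]$ and complete $(k-1)$-skeleton, and each $(k+1)$-subset is a face independently with probability $1/2$. From now on, \emph{face} means face of dimension $k$. A set is \emph{independent} if it contains no face. Logarithms are in base $2$, and $L=\log n$. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $k$ unless we say otherwise.

The function $F(m)=\binom m{k+1}$ is convex on the nonnegative integers, so the slope $\frac{F(m)-F(u)}{m-u}$ is nondecreasing in $u$ and in $m$. We set
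\[
K_r=\frac{F(2r)-F(r)}{r},\qquad D_r=n\,2^{-K_r},\qquad
r_*=\Big(\frac{(k+1)!\,L}{2^{k+1}-1}\Big)^{1/k}.
\]
Then $K_r=((r/r_*)^k+o(1))L$ for $r=O(r_*)$. By convexity,
\begin{equation}\label{eq:convex}
F(2r)-F(2r-j)\geq jK_r\qquad(0\leq j\leq r).
\end{equation}

Let $\mu(m)=\binom nm2^{-F(m)}$, and let $m_0$ be the largest $m$ with $\mu(m)\geq\sqrt n$. We have
\[
m_0\sim((k+1)!\,L)^{1/k},\qquad F(m_0)\sim m_0L,\qquad \binom{m_0}{k}\sim(k+1)L.
\]
We need the following form of the classical two-point concentration (see \cite{BE}).

\begin{lemma}\label{lem:alpha}
We have $\mu(m_0+1+j)\leq n^{-j/3}$ for all $j\geq1$. With high probability, $\alpha(X)\in\{m_0,m_0+1\}$.
\end{lemma}

\begin{proof}
For $m\geq m_0$ we have $\mu(m+1)/\mu(m)\leq n2^{-\binom mk}\leq n^{-0.9}$. This gives the first claim and $\alpha(X)\leq m_0+1$.

For $m=m_0$, the variance of the number of independent $m$-sets, divided by $\mu(m)^2$, is at most $\sum_{i>k}t_i$, where $t_i=\binom mi\binom{n-m}{m-i}2^{F(i)}/\binom nm$. Fix $\zeta>0$ with $(k+1)(1-\zeta)^k>3/2$. If $i\leq(1-\zeta)m$, then $t_i\leq(2m^2/n)^i2^{F(i)}\leq n^{-ci}$. Otherwise $t_i\leq(mn)^{m-i}2^{F(i)-F(m)}/\mu(m)\leq n^{-1/2}$. So the sum tends to $0$.
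\end{proof}

\begin{lemma}\label{lem:sample}
Let $a$ pairwise disjoint subsets of an $m$-set be given, each of size at most $k+1$, and let $m/4\leq s\leq m$. The proportion of $s$-subsets that contain none of them is at most $(m+1)e^{-ca}$.
\end{lemma}

\begin{proof}
Select each element independently with probability $s/m$. The result contains none of the given sets with probability at most $(1-4^{-k-1})^a$. It has size $s$ with probability at least $1/(m+1)$.
\end{proof}

We also use the dense case of the container theorem \cite{BMS,ST}. It follows from \cite[Corollary 3.6]{ST} by taking the parameter $\tau$ there to be a large multiple of $1/m$.

\begin{theorem}[\cite{BMS,ST}]\label{th:containers}
For every $\delta>0$ there is $C=C(k,\delta)$ with the following property. Every $(k+1)$-uniform hypergraph on $m\geq2$ vertices has a family of at most $m^C$ vertex sets, each spanning at most $\delta m^{k+1}$ edges, such that every independent set is contained in one of them.
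\end{theorem}

\section{The Lasserre hierarchy of a simplicial complex}\label{sec:lasserre}

\begin{definition}
For $r\geq1$, the number $\Las_r(X)$ is the maximum of $\sum_vy(\{v\})$ over the real functions $y$ on the subsets of $[n]$ of size at most $2r$ such that
\[
y(\emptyset)=1,\qquad y(S)=0\ \text{ if $S$ is not independent},\qquad
\big(y(U\cup V)\big)_{|U|,|V|\leq r}\succeq0.
\]
\end{definition}

Clearly $\alpha(X)\leq\Las_{r+1}(X)\leq\Las_r(X)$. Our results are as follows.

\begin{theorem}\label{th:threshold}
Let $X=X^k(n,1/2)$. There is $c>0$ such that, for every fixed $0<\varepsilon<1$, with high probability:
\begin{enumerate}
\item $\Las_r(X)\geq n^{c\varepsilon}$ for all $r\leq(1-\varepsilon)r_*$;
\item $\alpha(X)\leq\Las_r(X)<\alpha(X)+1$ for all $r\geq(1+\varepsilon)r_*$.
\end{enumerate}
Here $r_*=(1+o(1))(2^{k+1}-1)^{-1/k}\alpha(X)$. For graphs, $r_*=\frac23\log_2n$.
\end{theorem}

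\begin{theorem}\label{th:all}
There are $c,C>0$ such that, with high probability, for all $r\geq1$,
\[
L^{-C}D_r^{\,c}\leq\Las_r(X^k(n,1/2))\leq L^{C}(1+D_r).
\]
\end{theorem}

Part (1) of Theorem \ref{th:threshold} follows from Theorem \ref{th:all}, since $D_r\geq n^{\varepsilon-o(1)}$ in that range. For graphs $K_r=(3r-1)/2$, so Theorem \ref{th:all} says that
\[
\log\Las_r(G(n,1/2))=\Theta\big(\max\{r_*-r,0\}\big)+O(\log\log n).
\]
We do not determine the best exponents in Theorem \ref{th:all}.

Both upper bounds rest on one deterministic inequality. An \emph{extension} of an $r$-set $A$ is an $r$-set $B$, disjoint from $A$, such that $A\cup B$ is independent. Let $\ext(A)$ be the number of extensions of $A$.

\begin{proposition}\label{prop:ext}
Let $\omega\geq2r+2$ be real. If $\ext(A)\leq\binom{\omega-r}{r}$ for all $r$-sets $A$, then $\Las_r(X)\leq\omega$.
\end{proposition}

\begin{proof}
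Let $y$ be feasible. Let $\pE$ be the linear form on polynomials of degree at most $2r$, taken modulo $x_v^2=x_v$, with $\pE\prod_{v\in S}x_v=y(S)$. It is nonnegative on squares. Put $\xi=\sum_vx_v$, $a(t)=\binom tr$ and $b(t)=\binom{t-r}r$. Since $y(A)\geq0$ and $2y(A\cup B)\leq y(A)+y(B)$ for $r$-sets $A,B$,
\[
\pE\,a(\xi)b(\xi)=\sum_A\ \sum_{B\text{ extends }A}y(A\cup B)\leq b(\omega)\sum_Ay(A)=b(\omega)\,\pE\,a(\xi).
\]
Thus $\pE P(\xi)\leq0$ for $P(t)=a(t)(b(t)-b(\omega))$. We claim that
\begin{equation}\label{eq:tangent}
P(t)\geq a(\omega)b'(\omega)(t-\omega)\qquad\text{for all real }t.
\end{equation}
A nonnegative univariate polynomial is a sum of squares, so \eqref{eq:tangent} implies $\pE\xi\leq\omega$.

On $[2r-1,\infty)$ both $a$ and $b$ are nonnegative, increasing and convex, which gives \eqref{eq:tangent} there. For $t<2r-1$, convexity and $b(2r-1)=0$ show that the right side is at most $-a(\omega)b(\omega)$. If $0\leq t\leq2r-1$, then $|a(t)|$ and $|a(t)b(t)|=\binom{2r}r|\binom t{2r}|$ are at most $\binom{2r}r\leq a(\omega)/2$. Hence $|P(t)|\leq a(\omega)b(\omega)$. If $t<0$, then $P(t)\geq|a(t)|(|b(t)|-b(\omega))$. This is negative only if $|a(t)|\leq|b(t)|<b(\omega)\leq a(\omega)$, and then it is at least $-a(\omega)b(\omega)$.
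\end{proof}

\section{Extensions of independent sets}\label{sec:extensions}

\subsection{A bound at every level}

Suppose that $B$ has $j$ vertices outside a set $U\supseteq A$. By \eqref{eq:convex}, conditionally on the faces inside $U$, the probability that $B$ extends $A$ is at most $2^{-jK_r}$. There are at most $n^j$ choices for these $j$ vertices, so they contribute a factor of at most $D_r^{\,j}$ to a first moment.

\begin{proof}[Proof of the upper bound in Theorem \ref{th:all}]
By monotonicity we may assume $r\leq2r_*$. Let $t=\lceil L\rceil$. Choosing $t$ extensions one after the other gives
\[
\E\sum_A\ext(A)^t\leq n^r\Big(\sum_{j=0}^r(tr)^{r-j}D_r^{\,j}\Big)^t.
\]
So with probability at least $1-1/n$, every $A$ satisfies
\[
\ext(A)\leq2^{r+1}(r+1)\max\{tr,D_r\}^r\leq(8\max\{tr,D_r\})^r.
\]
Since $\binom{\omega-r}r\geq((\omega-r)/r)^r$, Proposition \ref{prop:ext} applies with $\omega=9r\max\{tr,D_r\}$. We finish with a union bound over $r$.
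\end{proof}

\subsection{The exact bound above the threshold}

In this subsection, constants may also depend on $\varepsilon$. By monotonicity we may assume that $\varepsilon$ is small and that $r=\lceil(1+\varepsilon)r_*\rceil$. Then $D_r\leq n^{-\varepsilon/2}$ and $(2+c)r\leq m_0\leq3r$. Put
\[
\Lambda=\binom{m_0-r}{r}.
\]
When $|m-m_0|$ and $|s-r|$ are at most a small multiple of $r$, changing $m$ or $s$ by one changes $\binom{m-r}s$ by a bounded factor.

Since $\binom{2r}k\geq K_r$, we can fix a small $\gamma_0>0$ such that $\binom mk\geq(1+\varepsilon/4)L$ for all $m\geq(2-\gamma_0)r$. We say that a vertex $v\notin T$ is \emph{free over} $T$ if no face inside $T\cup\{v\}$ contains $v$. If $|T|\geq(2-\gamma_0)r$, these events are independent and have probability at most $n^{-1-\varepsilon/4}$. A union bound shows that, with high probability,
\begin{equation}\label{eq:free}
\text{at most $Cr$ vertices are free over any $T$ with $(2-\gamma_0)r\leq|T|\leq2r$.}
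\end{equation}

The next three lemmas confine the extensions of $A$ to smaller and smaller sets. For a small $\delta>0$, let $m_1=\lceil(1-\delta)m_0\rceil$. We call a set \emph{sparse} if it has $m_1$ vertices and contains at most $\delta r^{k+1}$ faces.

\begin{lemma}\label{lem:sparse}
For every small fixed $\delta>0$, with high probability, every $r$-set $A$ with $\ext(A)\geq\Lambda$ is contained in a sparse set.
\end{lemma}

\begin{proof}
Let $\gamma\leq\gamma_0$ be small compared with $\delta$, and let $t=\lceil5/(\varepsilon\gamma)\rceil$. Consider the sequences $(A,B_1,\dots,B_t)$ in which each $B_i$ extends $A$ and has more than $\gamma r$ vertices outside the earlier sets. Their expected number is at most $n^r(r(tr)^rn^{-\varepsilon\gamma r/2})^t=o(1)$. So every $A$ lies in a set $U$ with $|U|\leq tr$ such that $|B\setminus U|\leq\gamma r$ for all extensions $B$.

By Theorem \ref{th:containers}, the independent subsets of $U$ are covered by $r^{O(1)}$ containers, each with at most $\delta r^{k+1}$ faces. If a container includes $A$ and has at least $m_1$ vertices, we are done. Otherwise, we count the extensions $B$ by choosing a container for $A\cup(B\cap U)$, then $B\cap U$, and then $B\setminus U$ using \eqref{eq:free}. We get
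\[
\ext(A)\leq r^{O(1)}\sum_{j\leq\gamma r}\binom{m_1-r}{r-j}\binom{Cr}{j}
\leq2^{(-c\delta+C\gamma\log(1/\gamma)+o(1))r}\Lambda<\Lambda.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:omega}
For every fixed $\delta_0>0$, with high probability, every $r$-set $A$ with $\ext(A)\geq\Lambda$ lies in a set $\Omega$, with $m_0+1\leq|\Omega|\leq m_0+\delta_0r$, that contains all but $o(\Lambda)$ of its extensions.
\end{lemma}

\begin{proof}
We take $\delta$ small. The expected number of sparse sets is at most
\[
n^{m_1}2^{-F(m_1)}\sum_{i\leq\delta r^{k+1}}\binom{F(m_1)}{i}\leq n^{\delta_1r},
\]
where $\delta_1\to0$ as $\delta\to0$. Call $v\notin Q$ \emph{special} for a sparse set $Q$ if it forms a face with at most $1/50$ of the $k$-subsets of $Q$. Since $\binom{m_1}k\geq1.9L$, this has probability at most $n^{-3/2}$. Let $\delta_2=4\delta_1/\varepsilon$. By the first moment, with high probability every sparse $Q$ has the following two properties. It has at most $\delta_2r$ special vertices, and every extension of an $r$-subset of $Q$ has at most $\delta_2r$ vertices outside $Q$.

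Given $A$, take a sparse $Q\supseteq A$ from Lemma \ref{lem:sparse}. Let $\Omega$ be a set of size $m_0+\lceil\delta_2r\rceil$ that contains $Q$ and its special vertices. For $0\leq j\leq\delta_2r$ and $v\notin\Omega$, let $\phi_j(v)$ be the proportion of $(r-j)$-sets $B_0\subseteq\Omega\setminus A$ such that $v$ is free over $A\cup B_0$. As $v$ is not special, it forms faces with $cr$ pairwise disjoint $k$-subsets of $Q$. By Lemma \ref{lem:sample}, $\phi_j(v)\leq\theta:=2^{-c'r}$, with $c'>0$ independent of $\delta$.

For \emph{fixed} $(\Omega,A,j)$, the variables $\min\{\phi_j(v),\theta\}$ are independent and have mean at most $n^{-1-\varepsilon/4}$. Using $e^x\leq1+2x$ on $[0,1]$, we see that their sum exceeds $2n^{-\varepsilon/4}+10rL\theta$ with probability at most $e^{-10rL}$. This allows a union bound over all such triples. Hence $\sum_{v\notin\Omega}\phi_j(v)\leq2^{-cr}$ for our set $\Omega$, again with $c$ independent of $\delta$. By \eqref{eq:free}, the number of extensions of $A$ that are not contained in $\Omega$ is at most
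\[
\sum_{1\leq j\leq\delta_2r}2^{-cr}\binom{|\Omega|-r}{r-j}\binom{Cr}{j}
\leq2^{(-c+C\delta_2\log(1/\delta_2)+o(1))r}\Lambda.
\]
This is $o(\Lambda)$ when $\delta$ is small enough.
\end{proof}

\begin{lemma}\label{lem:peel}
There is $\delta_0>0$ such that the following holds with high probability. Let $A$ be an independent $r$-set, and let $\Omega\supseteq A$ have size $m_0+1+j$ with $1\leq j\leq\delta_0r$. Put $x=j+\log^2r$. Then some $v\in\Omega\setminus A$ belongs to at most $e^{-x}\Lambda$ of the extensions of $A$ inside $\Omega$.
\end{lemma}

\begin{proof}
Let $M$ be a large constant, and put $f=M^2x^2r^{k-1}$. By Lemma \ref{lem:alpha}, the expected number of sets of size $m_0+1+j$ with at most $f$ faces is at most $n^{-j/3}(Cr^{k+1}/f)^f$. Moreover,
\[
\frac{f\log(Cr^{k+1}/f)}{jL}\leq CM^2\,\frac xj\cdot\frac xr\log\frac{Cr}{x}\leq\frac16
\]
if $\delta_0$ is small in terms of $M$. So with high probability every such $\Omega$ contains more than $f$ faces.

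Take a maximal family of faces $e\subseteq\Omega$ whose traces $e\setminus A$ are pairwise disjoint. If it has at least $Mx$ members, then by Lemma \ref{lem:sample} the set $\Omega$ contains at most $4re^{-cMx}\binom{|\Omega|-r}{r}$ extensions in all.

Otherwise, at most $(k+1)Mx$ vertices of $\Omega\setminus A$ meet all faces in $\Omega$, because $A$ is independent. One of them, say $v$, lies in at least $Mxr^{k-1}/(k+1)$ of these faces. Any other vertex lies in at most $(4r)^{k-1}$ of the faces through $v$, so $cMx$ of them pairwise meet only in $v$. Lemma \ref{lem:sample} now gives a bound of the same form for the extensions that contain $v$.

Finally, $\binom{|\Omega|-r}r\leq C^{j+1}\Lambda$, so the lemma holds when $M$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:threshold} (2)]
Write $\alpha=\alpha(X)\in\{m_0,m_0+1\}$. We show that every $A$ satisfies
\[
\ext(A)\leq(1-c)\binom{\alpha+1-r}{r}.
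\]
Proposition \ref{prop:ext} then applies with some $\omega<\alpha+1$.

The inequality is clear if $\ext(A)<\Lambda$. Otherwise, take $\Omega$ from Lemma \ref{lem:omega} and delete vertices one at a time by Lemma \ref{lem:peel}. We reach a set $\Omega'\supseteq A$ of size $m_0+1$ that contains all but $o(\Lambda)$ of the extensions. If $\alpha=m_0+1$, then $\Omega'$ contains at most $\binom{\alpha-r}r\leq\frac23\binom{\alpha+1-r}r$ of them. If $\alpha=m_0$, then $\Omega'$ contains a face $e$. At least a fraction $2^{-k-1}-o(1)$ of the $r$-subsets of $\Omega'\setminus A$ contain $e\setminus A$, and these are not extensions.
\end{proof}

\section{Diagrams and the moment matrix}\label{sec:diagrams}

We turn to the lower bound in Theorem \ref{th:all}. Let $d=\log D_r=L-K_r$. We may assume that $d\geq\log L$, since otherwise the bound is trivial. By monotonicity and $D_r\leq n$, we may also assume that $r\geq r_*/2$. Thus $r^k$ and $K_r$ are of order $L$.

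\subsection{A candidate solution}

Let $h=\lfloor c_0d/r^{k-1}\rfloor$, where $c_0$ is so small that $h\leq r$ and $3^khr^{k-1}\leq d/4$. For $0\leq b\leq d/4$, put
\[
K=L-2b,\qquad\Phi(m)=Km-F(m).
\]

\begin{lemma}\label{lem:gain}
There is $c_1>0$ such that the function $g(x)=c_1\min\{Lx,dr\}$ satisfies
\[
\Phi(m)-\Phi(u)\geq2g(m-u)\qquad\text{for }u\leq r\text{ and }u\leq m\leq2r+h.
\]
\end{lemma}

\begin{proof}
The slope of $F$ between $u$ and $m$ is at most its slope between $r$ and $2r+h$. This is at most $K_r+(h/r)(3r)^k\leq K-d/4$, which settles the case $m-u>r/2$. If $m-u\leq r/2$, the slope is at most that between $r$ and $\lceil3r/2\rceil$. This is at most $(1-c)K_r\leq K-c'L$.
\end{proof}

The function $g$ is nondecreasing and subadditive, and $g(h+1)\geq cdr$. We now fix
\[
b=\min\Big\{\frac d4,\frac{g(h+1)}{4r}\Big\}\geq cd,\qquad\eta=L^{-C_0},\qquad\lambda=\eta\,2^{-K-b},
\]
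where $C_0$ is a large constant. Note that $\lambda n=\eta2^b$.

For a $(k+1)$-set $e$, let $\chi_e=-1$ if $e$ is a face of $X$, and $\chi_e=1$ otherwise. Write $\chi_E=\prod_{e\in E}\chi_e$. All hypergraphs $(W,E)$ below are $(k+1)$-uniform. A \emph{path} is a sequence of distinct vertices, possibly just one, in which consecutive vertices lie in a common edge. For $|S|\leq2r$, define
\begin{equation}\label{eq:y}
y(S)=\sum_{(W,E)}\lambda^{|W|}\chi_E,
\end{equation}
where $S\subseteq W\subseteq[n]$, $|W\setminus S|\leq h$, and every vertex of $W$ is joined to $S$ by a path. The edges inside $S$ are unrestricted, so $y(S)$ has the factor $\prod_{e\subseteq S}(1+\chi_e)$. It therefore vanishes unless $S$ is independent. Also $y(\emptyset)=1$. It remains to prove positivity and to estimate the objective value.

\begin{definition}
A \emph{diagram} is a tuple $R=(W,E,U,V)$, where $(W,E)$ is a hypergraph with $W\subseteq[n]$, the \emph{ends} $U,V\subseteq W$ have size at most $r$, and every vertex is joined to $U\cup V$ by a path. Its \emph{interior} is $W\setminus(U\cup V)$, and it is \emph{trivial} if $W=U=V$. Its \emph{transpose} $R^T$ has the ends exchanged. Its \emph{value} is
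\[
\val(R)=\frac{\lambda^{|W|}\chi_E}{\sqrt{\nu(U)\nu(V)}},\qquad\text{where }\ \nu(U)=\lambda^{|U|}2^{F(|U|)}.
\]
\end{definition}

The \emph{matrix} of a family of diagrams has as its $(U,V)$ entry the sum of the values of the members with ends $U,V$. All our families are closed under adding and removing edges inside an end. Their matrices therefore vanish outside the independent sets, and we index them by the independent sets of size at most $r$. The matrix of the trivial diagrams is the identity $I$. The matrix $M$ of all diagrams with at most $h$ interior vertices has entries $y(U\cup V)/\sqrt{\nu(U)\nu(V)}$. So our goal is $M\succeq0$.

\subsection{Separators}

For $R_1=(W_1,E_1,U,T)$ and $R_2=(W_2,E_2,T,V)$ with $W_1\cap W_2=T$, let
\[
R_1\circ R_2=(W_1\cup W_2,\ E_1\triangle E_2,\ U,V).
\]
Then $\val(R_1)\val(R_2)=2^{-F(|T|)}\val(R_1\circ R_2)$. For given $W_1,W_2$, exactly $2^{F(|T|)}$ pairs have the same composition, and they differ only in the edges inside $T$. Hence cutting a diagram in this way, and summing over these pairs, preserves its value.

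A \emph{$(U,Y)$-separator} is a set $T$ that meets every path from $U$ to $Y$. Let $N(T)$ be the set of vertices that can be reached from $U$ by a path avoiding $T$. We use Menger's theorem, and the standard consequence of the submodularity of cuts that there is a \emph{leftmost} minimum separator $T$: it satisfies $N(T)\subseteq N(T')$ for every minimum separator $T'$.

A diagram $(W,E,U,T)$ is a \emph{left diagram} if $T$ is its only $(U,T)$-separator of size at most $|T|$, and $N(T)=W\setminus T$. It then contains $|T|$ disjoint paths from $U$ to $T$, and it is either trivial or has $|U|>|T|$. A diagram is a \emph{middle diagram} if its ends have the same size $t$ and are joined by $t$ disjoint paths.

\begin{lemma}\label{lem:split}
Let $R=(W,E,U,V)$ be a diagram and $V\subseteq Y\subseteq W$. Up to the edges inside the common end $T$, there is exactly one way to write $R=\sigma\circ R'$, where $\sigma$ is a left diagram, and $R'$ contains $Y$ and has $|T|$ disjoint paths from $T$ to $Y$.
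\end{lemma}

\begin{proof}
Take the leftmost minimum $(U,Y)$-separator $T$, and give $\sigma$ and $R'$ the vertex sets $N(T)\cup T$ and $W\setminus N(T)$. Menger's theorem provides the paths. A $(U,T)$-separator of $\sigma$ of size at most $|T|$ is a minimum $(U,Y)$-separator of $R$. It therefore avoids $N(T)$, and equals $T$.

Conversely, in any such decomposition we can concatenate paths, so $T$ is a minimum $(U,Y)$-separator. The leftmost one lies in $\sigma$ and separates $U$ from $T$, so it equals $T$. The vertex set of $\sigma$ is then $N(T)\cup T$.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $\sigma_1$ be a left diagram. Then $\sigma_1\circ\gamma$ is a left diagram if and only if $\gamma$ is.
\end{lemma}

\begin{proof}
Let $\sigma_1$ have vertex set $W_1$ and ends $U,T_1$, and let $\gamma$ have ends $T_1,T$. Choose disjoint paths $P_t$ in $\sigma_1$ from $U$ to the vertices $t\in T_1$. These paths show that the conditions on $N(T)$ for $\gamma$ and for $\sigma_1\circ\gamma$ are equivalent. Every $(T_1,T)$-separator of $\gamma$ is a $(U,T)$-separator of $\sigma_1\circ\gamma$, which gives one implication.

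Now let $\gamma$ be a left diagram, and let $S$ be a $(U,T)$-separator of $\sigma_1\circ\gamma$ with $|S|\leq|T|$. The set $(S\setminus W_1)\cup\{t:P_t\text{ meets }S\}$ separates $T_1$ from $T$ in $\gamma$ and has size at most $|S|$, so it equals $T$. Hence $S\setminus W_1=T\setminus T_1$ and $|S\cap W_1|=|T\cap T_1|$. Then $(S\cap W_1)\cup(T_1\setminus T)$ separates $U$ from $T_1$ in $\sigma_1$ and has size at most $|T_1|$, so it equals $T_1$. Thus $S=T$.
\end{proof}

\subsection{The factorization}

A \emph{word} is a sequence $\ww=R_1\cdots R_\ell$ of diagrams $R_j=(W_j,E_j,T_{j-1},T_j)$, whose vertex sets may overlap arbitrarily. Its ends are $T_0,T_\ell$, its value is $\prod_j\val(R_j)$, and $W(\ww)=\bigcup_jW_j$. The matrix of a family of words is defined as for diagrams.

The \emph{unfolding} of $\ww$ is the disjoint union of the $W_j$, in which the two copies of $T_j$ are identified for $0<j<\ell$. Let $|\ww|$ be its size and $Z=T_0\cap\dots\cap T_\ell$, and put
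\[
\hid(\ww)=|\ww|-|T_0|-|T_\ell|+|Z|.
\]
This is the number of vertices of the unfolding outside the two ends. It does not change when a diagram of the word is cut in two.

Let $\cc$ be a word with ends $T,T'$. For left diagrams $\gamma,\gamma'$ with right ends $T,T'$, define
\[
J=(W(\gamma)\setminus T)\cap(W(\cc)\cup W(\gamma')),\qquad
J'=(W(\gamma')\setminus T')\cap(W(\cc)\cup W(\gamma)).
\]
The pair $(\gamma,\gamma')$ is \emph{clean} for $\cc$ if $J=J'=\emptyset$. Let $T_1,T_1'$ be the left ends of $\gamma,\gamma'$. The pair is \emph{tight} for $\cc$ if it is not clean, $\gamma$ has $|T_1|$ disjoint paths from $T_1$ to $T\cup J$, and $\gamma'$ has $|T_1'|$ disjoint paths from $T_1'$ to $T'\cup J'$.

The \emph{cores} of depth $0$ are the middle diagrams. The cores of depth $i+1$ are the words $\gamma\cc\gamma'^T$, where $\cc$ is a core of depth $i$ and $(\gamma,\gamma')$ is tight for $\cc$. Each step increases the total size of the two ends, so the depth is at most $2r$. The \emph{sign} of a core of depth $i$ is $(-1)^i$.

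From now on we keep only the diagrams with at most $h$ interior vertices. Let $\LL$ be the matrix of the left diagrams, and let $Q$ be the signed matrix of the cores. Let $H$ be the matrix of the words $\sigma\cc\sigma'^T$ with $\hid>h$, where $\sigma,\sigma'$ are left diagrams and $\cc$ is a core, counted with the sign of $\cc$.

\begin{proposition}\label{prop:factor}
We have $M=\LL Q\LL^T-H$.
\end{proposition}

\begin{proof}
For a word $\cc$, let $[\cc]$ be the matrix of the words $\sigma\cc\sigma'^T$ with $\hid\leq h$, where $\sigma,\sigma'$ are left diagrams. Let $\langle\cc\rangle$ be the part of it in which $(\sigma,\sigma')$ is clean. The bound on the interiors holds automatically in these words.

Apply Lemma \ref{lem:split} with $Y=V$ to a diagram, and then apply it to the transpose of the remainder. This writes the diagram as $\sigma\circ\tau\circ\sigma'^T$, with $\tau$ a middle diagram and $(\sigma,\sigma')$ clean. Conversely, every such triple arises in this way, by concatenation of paths and the uniqueness in the lemma. So $M=\sum_\tau\langle\tau\rangle$.

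Now let $(\sigma,\sigma')$ be a pair that is not clean for $\cc$, with overlap sets $J,J'$. Apply Lemma \ref{lem:split} with $Y=T\cup J$ and with $Y=T'\cup J'$, to write $\sigma=\sigma_1\circ\gamma$ and $\sigma'=\sigma_1'\circ\gamma'$. By Lemma \ref{lem:compose}, $\gamma$ and $\gamma'$ are left diagrams. They contain $J$ and $J'$, so $(\gamma,\gamma')$ is tight for $\cc$ with the same overlap sets, and $(\sigma_1,\sigma_1')$ is clean for $\gamma\cc\gamma'^T$. The same two lemmas show that this construction can be reversed. Therefore
\[
\langle\cc\rangle=[\cc]-\sum_{(\gamma,\gamma')\text{ tight}}\langle\gamma\cc\gamma'^T\rangle.
\]
By iteration, $M$ is the signed sum of $[\cc]$ over all cores. The product $\LL Q\LL^T$ consists of these terms and of the terms of $H$.
\end{proof}

\section{Positivity of the moment matrix}\label{sec:norms}

For a random matrix $\Gamma$ we write $\|\Gamma\|_{p}=(\E\|\Gamma\|^{p})^{1/p}$, where $\|\Gamma\|$ is the operator norm.

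\subsection{Families of diagrams}

Let $W$ be an abstract set with $|W|\leq2r+h$. Let $U\subseteq Y^-\subseteq W$ and $V\subseteq Y^+\subseteq W$, where $u=|U|$ and $v=|V|$ are at most $r$. Let $s\geq|U\cap V|$. Consider a family $\EE$ of edge sets on $W$, in each of which every vertex is joined to $U\cup V$ and there are $s$ disjoint paths from $Y^-$ to $Y^+$.

Assign pairwise disjoint subsets of $[n]$ to the elements of $W$, and consider the maps $\varphi$ that send each element into its subset. Let $\Gamma$ be the matrix, indexed by such maps on $Y^-$ and on $Y^+$, with entries
\[
\Gamma(\psi^-,\psi^+)=\sum_{\varphi\,:\ \varphi|_{Y^\pm}=\psi^\pm}\ \sum_{E\in\EE}\val\big(\varphi(W,E,U,V)\big).
\]
The point of the next lemma is that it involves no factor $|\EE|$.

\begin{lemma}\label{lem:trace}
For every integer $t\geq1$,
\[
\|\Gamma\|_{2t}\leq n^{\frac{|W|}{2t}}\,(2t)^{|W\setminus(U\cap V)|}\,\eta^{|W|-\frac{u+v}2}\;2^{\,b(\frac{u+v}2-s)-g(|W|+s-u-v)}.
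\]
\end{lemma}

\begin{proof}
The trace of $(\Gamma\Gamma^T)^t$ is a sum over sequences $(\varphi_i,E_i)_{1\leq i\leq2t}$, in which consecutive maps agree alternately on $Y^+$ and on $Y^-$, cyclically. A term has nonzero expectation only if every $(k+1)$-set belongs to an even number of the sets $\varphi_i(E_i)$. We count these terms.

Put $\varphi_0=\varphi_{2t+1}=\varphi_1|_{Y^-}$. For $1\leq i\leq 2t$, let $A_i$ be the set of $x\in W$ such that $\varphi_i(x)=\varphi_{i'}(x)$ for some $i'<i$. Define $B_i$ in the same way with $i'>i$, and let $S_i=A_i\cap B_i$. One of $A_i,B_i$ contains $Y^-$ and the other contains $Y^+$. Every edge of $E_i$ is repeated at another step, so it lies in $A_i$ or in $B_i$. It follows that $A_i\cup B_i=W$ and that $S_i$ separates $Y^-$ from $Y^+$. In particular $|S_i|\geq s$.

The sets $A_i,B_i$ are determined by the pattern of equalities among the values $\varphi_i(x)$. There are at most $(2t)^{2t|W\setminus(U\cap V)|}$ such patterns. Each value that is not taken by $\varphi_0$ has one first and one last occurrence. So a pattern is realized by at most
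\[
n^{|W|}\prod_in^{(|W|-|S_i|)/2}
\]
sequences of maps.

Fix the maps. At step $i$, the available edges are the $(k+1)$-subsets of $A_i$ or of $B_i$. If a $(k+1)$-subset of $[n]$ is available at $a\geq1$ steps, there are $2^{a-1}$ ways to use it an even number of times. At each of these steps it comes from a subset of $S_i$, except possibly at the first and the last. We may therefore charge a factor $2$ to each available edge inside $S_i$, and a factor $\sqrt2$ to each other available edge. So the number of choices of $(E_i)$ is at most $\prod_i2^{(F(|A_i|)+F(|B_i|))/2}$.

We now use $n=2^{K+2b}$, $|A_i|+|B_i|=|W|+|S_i|$ and $\nu(U)=\eta^u2^{-bu-\Phi(u)}$. Step $i$ contributes
\begin{multline*}
\frac{\lambda^{|W|}\,n^{(|W|-|S_i|)/2}\,2^{(F(|A_i|)+F(|B_i|))/2}}{\sqrt{\nu(U)\nu(V)}}\\
=\eta^{|W|-\frac{u+v}2}\;2^{\,b(\frac{u+v}2-|S_i|)}\;2^{-(\Phi(|A_i|)+\Phi(|B_i|)-\Phi(u)-\Phi(v))/2}.
\end{multline*}
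One of $A_i,B_i$ contains $U$ and the other contains $V$. By Lemma \ref{lem:gain} and the subadditivity of $g$, the last factor is at most $2^{-g(|W|+|S_i|-u-v)}$. Since $|S_i|\geq s$, the lemma follows.
\end{proof}

\subsection{Families of words}

The \emph{shape} of a word is the isomorphism type of the set system $(W_1,\dots,W_\ell,T_0,\dots,T_\ell)$. It determines $N=|\ww|-|Z|$ and the sets
\[
Y_j^-=W_j\cap(T_0\cup W_1\cup\dots\cup W_{j-1}),\qquad
Y_j^+=W_j\cap(W_{j+1}\cup\dots\cup W_\ell\cup T_\ell).
\]
We consider shapes with $\ell\leq4r+3$ and $|W_j|\leq2r+h$.

A \emph{class} $\CC$ consists of a shape and, for each $j$, a family $\EE_j$ of edge sets on $W_j$ and an integer $s_j\geq|T_{j-1}\cap T_j|$. We require that the families are invariant under the automorphisms of the shape, and that each member of $\EE_j$ has $s_j$ disjoint paths from $Y_j^-$ to $Y_j^+$. Let $\Gamma_\CC$ be the matrix of the words of this shape with $E_j\in\EE_j$ for all $j$. Put
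\begin{gather*}
s(\CC)=\sum_{j=1}^\ell s_j-\sum_{j=1}^{\ell-1}|T_j|,\\
\beta(\CC)=b\Big(\frac{|T_0|+|T_\ell|}2-s(\CC)\Big)-g\big(|\ww|+s(\CC)-|T_0|-|T_\ell|\big).
\end{gather*}

\begin{proposition}\label{prop:words}
Suppose that for each shape with $N\geq1$ we are given at most one class $\CC$, with a real coefficient $|a_\CC|\leq2^{-\beta(\CC)}$. If $C_0$ is large enough, then $\|\sum_\CC a_\CC\Gamma_\CC\|\leq1/2$ with probability at least $1-1/n$.
\end{proposition}

\begin{proof}
Fix a class, and represent its shape on a set $\Omega$. Fix also the image of $Z$ in $[n]$, which we identify with $Z$. Let $\Gamma_Z$ be the sum of the values over the edge sets and over all injections of $\Omega\setminus Z$ into $[n]\setminus Z$. We view it as a matrix indexed by the restrictions of the injection to $T_0\setminus Z$ and to $T_\ell\setminus Z$. As $Z$ varies, every word of the class is counted the same positive number of times. A given end arises from at most $r^N$ choices of $Z$ and of the restriction. The Cauchy--Schwarz inequality therefore gives
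\[
\|\Gamma_\CC\|\leq r^N\max_Z\|\Gamma_Z\|.
\]

Let $N'=|\Omega\setminus Z|\leq N$, and color $[n]\setminus Z$ uniformly at random with the elements of $\Omega\setminus Z$. Then $\Gamma_Z$ is $N'^{N'}$ times the average, over the colorings, of the same sum restricted to the maps that respect the colors. Such maps are automatically injective. For this reason the restricted sum is a product of $\ell$ matrices. The index between the factors $j$ and $j+1$ is a map on
\[
(W_1\cup\dots\cup W_j)\cap(W_{j+1}\cup\dots\cup W_\ell).
\]
The $j$-th factor acts as the identity on the coordinates outside $W_j$. On the other coordinates it is the matrix of Lemma \ref{lem:trace} for $(W_j,Y_j^\pm,\EE_j)$, where the elements of $Z$ are assigned singletons.

Take $t=2r\lceil L\rceil$, and apply H\"older's inequality together with Lemma \ref{lem:trace} for the exponent $2t\ell$. A vertex of the unfolding lies outside $T_{j-1}\cap T_j$ for at most two of the diagrams that contain it, and for none if it is in $Z$. Hence $\sum_j|W_j\setminus(T_{j-1}\cap T_j)|\leq2N$. The exponents of $\eta$ add up to $|\ww|-(|T_0|+|T_\ell|)/2\geq N/2$. By the subadditivity of $g$, the exponents of $2$ add up to at most $\beta(\CC)$. The maximum over $Z$ costs a factor of at most $n^{r/2t}$. Since $N\leq L^3$, we obtain
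\[
\|\Gamma_\CC\|_{2t}\leq n^{4r/2t}\,(rN)^N(2t\ell)^{2N}\eta^{N/2}\,2^{\beta(\CC)}\leq2\,(L^C\eta^{1/2})^N\,2^{\beta(\CC)}.
\]

A shape is determined by $\ell$, by $|Z|$, and by the following data on the other $N$ vertices of the unfolding: the interval of diagrams that contain each one, whether it lies in $T_0$ and in $T_\ell$, and which of them coincide. So there are at most $L^{CN}$ shapes for each $N\geq1$. For $C_0$ large, $\|\sum_\CC a_\CC\Gamma_\CC\|_{2t}\leq1/4$, and Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:all}]
Once the shape is fixed, the overlap sets $J,J'$ are fixed, and the conditions that define left diagrams and cores bear on each diagram separately. So $\LL$, $Q$ and $H$ are signed sums of matrices of classes. We choose the numbers $s_j$ as follows:
\begin{itemize}
\item for a middle diagram, the size of its ends;
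\item for a member of a tight pair, the size of its outer end;
\item for a left diagram in $\LL$, or for $\sigma,\sigma'$ in $H$, the size of its inner (smaller) end.
\end{itemize}
The second choice is allowed because the vertices of $J$ occur to the right of $\gamma$ in the word, and those of $J'$ occur to the left of $\gamma'^T$.

Consider a core with ends $T,T'$ whose middle diagram has ends of size $t_0$. Then $|T|,|T'|\geq t_0\geq|Z|$, and the sum that defines $s(\CC)$ telescopes:
\begin{equation}\label{eq:telescope}
s(\CC)=|T|+|T'|-t_0\geq\frac{|T|+|T'|}2\geq|Z|.
\end{equation}
This value does not change when $\sigma$ and $\sigma'$ are attached. We apply Proposition \ref{prop:words} four times.

\emph{The matrix $Q$.} The cores with $N=0$ are the trivial diagrams. The others have $\beta\leq0$ by \eqref{eq:telescope}. So $\|Q-I\|\leq1/2$. As $Q$ is symmetric, $Q\succeq I/2$.

\emph{The matrix $\LL$.} A nontrivial left diagram with ends $U,T$ has $\beta\leq b(|U|-|T|)/2$. If $B$ is the diagonal matrix with entries $2^{b|U|/2}$, then $\|B^{-1}\LL B-I\|\leq1/2$. Hence $\|\LL^{-1}\|\leq2\cdot2^{br/2}$.

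\emph{The matrix $H$.} By \eqref{eq:telescope}, the argument of $g$ in $\beta(\CC)$ is at least $\hid(\ww)\geq h+1$. So $\beta\leq br-g(h+1)\leq-3br$, and $\|H\|\leq2^{-3br}/2$.

\emph{The objective value.} A diagram whose two ends are the same singleton has $s=1$ and $\beta\leq0$. So $|y(\{v\})/\lambda-1|\leq1/2$ for every vertex $v$.

Since $br\geq1$ for large $n$, Proposition \ref{prop:factor} gives
\[
M\succeq\big(\tfrac18\,2^{-br}-\tfrac12\,2^{-3br}\big)I\succeq0.
\]
Thus the function \eqref{eq:y} is feasible with probability at least $1-4/n$, and then
\[
\Las_r(X)\geq\lambda n/2=\eta2^b/2\geq L^{-C}D_r^{\,c}.
\]
A union bound over the $O(L)$ relevant values of $r$ completes the proof.
\end{proof}

\section{The theta numbers of $G(n,1/2)$}\label{sec:theta}

We finish by answering the question of \cite{BGP} for the numbers $\vartheta_\ell(G)$, $1\leq\ell\leq\alpha(G)$, themselves. These numbers only see pairs of $\ell$-sets that differ in one vertex. This makes them much easier to analyze, and the argument is essentially that of Feige and Krauthgamer \cite{FK}.

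\begin{proposition}
Let $G=G(n,1/2)$. There are $c,C,C'>0$ such that, with high probability,
\[
c\sqrt{n2^{-\ell}}\leq\vartheta_\ell(G)\leq C'\ell\sqrt{n2^{-\ell}}\qquad\text{whenever }n2^{-\ell}\geq CL^2,
\]
and $\vartheta_\ell(G)\leq C'L^3$ for all larger $\ell\leq\alpha(G)$.
\end{proposition}

\begin{proof}
Let $V_T$ be the set of vertices that are free over $T$, and let $i_\ell$ be the number of independent $\ell$-sets. The inequalities of \cite[Section 9.2]{BGP} give
\[
\frac{(\ell+1)\,i_{\ell+1}/i_\ell}{\max_T|\lambda_{\min}(\overline G[V_T])|}\leq\vartheta_\ell(G)\leq\ell\max_T\vartheta(G[V_T]),
\]
where $T$ runs over the independent sets of size $\ell-1$.

Suppose that $n2^{-\ell}\geq CL^2$. By Chernoff's bound, $|V_T|$ is within a factor $2$ of $n2^{-|T|}$ for all $|T|\leq\ell$. Given $V_T$, the $\pm1$ adjacency matrix of $G[V_T]$ has norm $O(\sqrt{|V_T|})$, except with probability $e^{-|V_T|}$. A union bound over $T$ then shows that both maxima are $O(\sqrt{n2^{-\ell}})$. The numerator on the left is the average of $|V_T|$ over the independent $\ell$-sets, so the first claim follows. For larger $\ell$ the sets $V_T$ only shrink, and $\vartheta(G[V_T])\leq|V_T|=O(L^2)$.
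\end{proof}

So $\vartheta_\ell(G)$ is within a polylogarithmic factor of $\alpha(G)$ precisely when $\ell\geq\log_2n-O(\log\log n)$. At the level $(2/3+\varepsilon)\log_2n$, where the Lasserre bound already determines $\alpha(G)$, it is still $n^{1/6-\varepsilon/2+o(1)}$.

\end{document}
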